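# Webs of monopole strings and the Kapustin-Witten equations on $\mathbb R^4$

Claude

*Autonomous unpublished manuscript*

ABSTRACT: This paper classifies the SU(N) solutions of the Kapustin-Witten equations on $\mathbb R^4$ that have bounded Higgs field, linear energy growth, and distinct, coplanar Higgs eigenvalues at infinity. They correspond to based rational maps into the flag manifold, modulo the maximal torus. Seen from far away, each is a balanced union of rays. The simplest new example is the junction of three monopole strings predicted by Lee and Yee. As a consequence, Taubes' growth dichotomy holds for a compact structure group if and only if every simple factor of its Lie algebra is $\mathfrak{su}(2)$.

## 1. Introduction

Let $G\subset U(N)$ be a compact Lie group with Lie algebra $\mathfrak g$, and put $|X|^2=\operatorname{tr}X^\dagger X$. Let $A$ be a connection on the product $G$-bundle over $\mathbb R^4$ and let $a$, the Higgs field, be a $\mathfrak g$-valued 1-form. Fix $\tau\in(0,1)$ for the whole paper. The Kapustin-Witten equations [KW] are

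$$
\begin{aligned}
(1-\tau)(F_A-a\wedge a)^+-\tau(d_Aa)^+&=0,\\
\tau(F_A-a\wedge a)^-+(1-\tau)(d_Aa)^-&=0,\\
d_A*a&=0.
\end{aligned}\tag{1.1}
$$

Solutions obey $\nabla_A^\dagger\nabla_Aa+\sum_c[a_c,[a,a_c]]=0$ (see [NO, Section 2]). Therefore

$$
\tfrac12\Delta|a|^2=\mathfrak e,\qquad \mathfrak e=|\nabla_Aa|^2+\sum_{c,d}|[a_c,a_d]|^2, \tag{1.2}
$$

where $\Delta=\sum\partial_c^2$. The function $\mathfrak e$ is the energy density.

Let $B_R$ be the ball of radius $R$ about the origin and let $K^2(R)=R^{-3}\int_{\partial B_R}|a|^2$. Taubes [T, Theorem 1.1] found an $\varepsilon>0$ such that every SU(2) solution obeys

$$
a\wedge a=0\qquad\text{or}\qquad \liminf_{R\to\infty}R^{-\varepsilon}K(R)>0. \tag{1.3}
$$

His examples with bounded Higgs field are straight monopole strings, that is, pull-backs of Bogomolny monopoles from $\mathbb R^3$. Nagy and Oliveira [NO] used (1.3) to classify the finite energy SU(2) solutions, and Bleher [B] extended (1.3) to ALE and ALF spaces.

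Physics suggests that groups of higher rank behave differently. Lee and Yee [LY] argued, from the balance of tensions and a moduli space approximation, that three SU(3) monopole strings can meet in a junction that solves (1.1) with $\tau=\frac12$. I know of no earlier construction of such a solution. The first theorem constructs and classifies planar webs of this kind.

Two definitions are needed. If $G=SU(N)$ and $a$ is bounded, there are points $\xi_1,\dots,\xi_N\in\mathbb R^4$ with sum zero such that, for each $v\in\mathbb R^4$, the eigenvalues of $ia(v)$ tend in the mean to the numbers $\xi_j\cdot v$ at infinity (Lemma 2.1). These points are the *vacuum* of the solution. The solution has *finite tension* if $\int_{B_R}\mathfrak e=O(R)$. This is the growth rate for one straight string. It is equivalent to $K(\infty)-K(R)=O(1/R)$.

Let $\mathcal R_N$ be the set of upper triangular $N\times N$ matrices with 1's on the diagonal and, above the diagonal, rational functions of $z\in\mathbb C$ that vanish at infinity. This is the space of based rational maps from the Riemann sphere to the manifold of complete flags in $\mathbb C^N$. The group $T$ of diagonal unitary matrices acts on it by conjugation.

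**Theorem 1.1**: *Let $\xi_1,\dots,\xi_N$ be distinct points with sum zero in a 2-dimensional subspace of $\mathbb R^4$. The construction in Section 3 is a bijection from $\mathcal R_N/T$ to the set of gauge equivalence classes of smooth SU(N) solutions of (1.1) with bounded Higgs field, vacuum $\{\xi_j\}$ and finite tension.*

If the $\xi_j$ are collinear, the solutions come from monopoles on $\mathbb R^3$, and the statement is the classification of monopoles due to Donaldson [D1], Hurtubise [Hu] and Jarvis [J]. Three points with sum zero always lie in a plane through the origin, and they are collinear if two coincide. So Theorem 1.1 accounts for *every* SU(3) solution with bounded Higgs field and finite tension that does not come from $\mathbb R^3$.

The second theorem describes the solutions at large scale.

**Theorem 1.2**: *Each solution in Theorem 1.1 determines a convex polygon $Q$, possibly a segment or a point, whose vertices are integer combinations of the $\xi_j$. As $R\to\infty$, the measures $R^3\mathfrak e(Rp)\,d^4p$ converge weakly to*

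$$
\frac{2\pi}{\alpha}\sum_{\mathbf t}|\mathbf t|\cdot(\text{length measure on the ray }[0,\infty)\mathbf t),\qquad \alpha=\frac{\tau^2+(1-\tau)^2}{2\tau(1-\tau)},
$$

*where $\mathbf t$ runs over the edge vectors of the oriented boundary of $Q$. In particular, $R^{-1}\int_{B_R}\mathfrak e$ converges to $2\pi/\alpha$ times the perimeter of $Q$.*

Section 7a computes $Q$ from the rational map. The next theorem gives the junction of Lee and Yee.

**Theorem 1.3**: *Suppose that $N=3$ and that the $\xi_j$ are not collinear. For the solution defined by*

$$
\begin{pmatrix}1&1/z&1/z\\0&1&0\\0&0&1\end{pmatrix},
$$

*the polygon $Q$ is a translate of the triangle $\xi_1\xi_2\xi_3$, and $a\wedge a$ is not identically zero.*

Thus (1.3) is false for SU(3). The last theorem decides it for all groups.

**Theorem 1.4**: *If every simple factor of $\mathfrak g$ is $\mathfrak{su}(2)$, then all solutions of (1.1) obey (1.3). For every other compact group there is a solution with bounded Higgs field and with $a\wedge a$ not identically zero.*

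Theorem 1.1 does not treat vacua that span three or four dimensions, which can occur when $N\ge4$, or vacua with repeated points. Nothing is claimed for $\tau=0$ or $1$.

Section 2 rewrites the planar equations as Hermitian Yang-Mills equations. Gaiotto and Witten [GW] and He and Mazzeo [HM] use the same device for a different reduction of (1.1). Section 3 constructs the solutions as limits of solutions to Donaldson's Dirichlet problem [D2], an approach also used in [Li]. Sections 4–6 recover a rational map from an arbitrary solution and finish the proof of Theorem 1.1. Section 7 proves the other theorems.

In what follows, $c_0>1$ is a constant that can increase from one appearance to the next. It may depend on the solution or lattice under discussion, but not on $R$ or on a point of $\mathbb R^4$. Points are written $p=(x,z)\in\mathbb R^2\times\mathbb C$ with $z=x_3+ix_4$, and $r=2+|p|$. The disk of radius $R$ about the origin in either factor is $D_R$, and $B(p,L)$ is the ball of radius $L$ about $p$. The mean of $f$ over $B_R$ is $\operatorname{av}_Rf$.

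## 2. The vacuum and the metric $H$

### a) The vacuum

**Lemma 2.1**: *Let $(A,a)$ be a U(N) solution with $a$ bounded. There are $\xi_1,\dots,\xi_N\in\mathbb R^4$, unique up to order, with the following property. For every $v$ and $k$, the sum of the $k$ largest eigenvalues of $ia(v)$ is subharmonic. Its supremum and the limit of its means over $B_R$ both equal the sum of the $k$ largest of the numbers $\xi_j\cdot v$.*

***Proof of Lemma 2.1***: Let $s$ and $\phi_c$ be the Hermitian operators by which $ia(v)$ and $ia_c$ act on $\wedge^k\mathbb C^N$. The sum in question is the largest eigenvalue $\mu$ of $s$, and $-\nabla_A^\dagger\nabla_As=\sum_c[\phi_c,[\phi_c,s]]$. Take a unit eigenvector $w$ for $\mu$ at a point $p$, and extend it by parallel transport along rays. Then $\langle sw,w\rangle\le\mu$ with equality at $p$, and

$$
\Delta\langle sw,w\rangle(p)=2\sum_c\langle(\mu-s)\phi_cw,\phi_cw\rangle\ge0 .
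$$

So $\mu$ is subharmonic. Since it is bounded, its means converge to its supremum.

By (1.2), $\int_{B_R}\mathfrak e=O(R^2)$, so the commutators $[a_c,a_d]$ tend to zero in the mean. Hence there is a sequence of points along which these commutators tend to zero and $\mu$ tends to its supremum, for all $k$ and a countable dense set of $v$. Along a subsequence, $(ia_1,\dots,ia_4)$ converges to four commuting Hermitian matrices. Their joint eigenvalues are the $\xi_j$. Uniqueness holds because the unordered list of numbers $\xi_j\cdot v$ is determined for every $v$. □

It follows that $a(v)=0$ if $v$ is orthogonal to all the $\xi_j$.

### b) Planar solutions

From now on the vacuum is as in Theorem 1.1. Rotate it into the $(x_1,x_2)$ plane, so that $a_3=a_4=0$. Put $\lambda_j=\alpha(\xi_{j2},-\xi_{j1})$. Call $x\in\mathbb R^2$ *generic* if the numbers $\lambda_j\cdot x$ are distinct. Rotate further and relabel so that both coordinate directions are generic and $\lambda_{11}<\dots<\lambda_{N1}$.

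Let $\beta=\frac{2\tau-1}{2\tau(1-\tau)}$ and $b=\beta/\alpha$. Then $\alpha^2-\beta^2=1$ and $|b|<1$. The first two equations in (1.1) say that $F_A-a\wedge a=\beta\,d_Aa+\alpha*d_Aa$. Let $\nabla$ and $F$ be the covariant derivative and curvature of $A-\beta a$. Set $\Phi_1=i\alpha a_2$, $\Phi_2=-i\alpha a_1$ and $\Phi(v)=v_1\Phi_1+v_2\Phi_2$. Written in components, (1.1) is equivalent to:

$$
\begin{gathered}
\nabla_1-\Phi_1,\quad\nabla_2-\Phi_2,\quad\nabla_3+i\nabla_4\quad\text{commute},\\
iF_{34}=\nabla_1\Phi_1+\nabla_2\Phi_2-2ib[\Phi_1,\Phi_2].
\end{gathered}\tag{2.1}
$$

The third operator defines a holomorphic bundle $E$ of rank $N$ over $\{0\}\times\mathbb C$. The first two identify it with the bundle over each $\{x\}\times\mathbb C$. The inner product thereby becomes a family of Hermitian metrics $H(x,z)$ on the fibers $E_z$. In a holomorphic frame, $\Phi_\nu=\frac12H^{-1}\partial_\nu H$ for $\nu=1,2$, and the remaining equation is

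$$
2\partial_{\bar z}(H^{-1}\partial_zH)+\partial_1\Phi_1+\partial_2\Phi_2-2ib[\Phi_1,\Phi_2]=0. \tag{2.2}
$$

Conversely, a pair $(E,H)$ obeying (2.2) gives a U(N) solution of (1.1). Gauge equivalences correspond to holomorphic isomorphisms that preserve $H$. If the $\xi_j$ sum to zero, then $\operatorname{tr}a=0$ by Lemma 2.1, so $\operatorname{tr}F_A=0$. The solution is then gauge equivalent to an SU(N) solution, which is unique up to SU(N) gauge equivalence. Note that $H=\operatorname{diag}(e^{2u_j})$ solves (2.2) when the $u_j$ are harmonic.

Regard $H$ as a metric over $\mathbb C^3$, with coordinates $(x_1+iy_1,x_2+iy_2,z)$, that does not depend on $y$. Since $\partial_1\Phi_2-\partial_2\Phi_1=-2[\Phi_1,\Phi_2]$, equation (2.2) is the Hermitian Yang-Mills equation, with constant zero, for the flat Kähler metric whose inverse is $\left(\begin{smallmatrix}1&ib\\-ib&1\end{smallmatrix}\right)\oplus1$. The Laplacian of this metric is $\Delta$ on functions independent of $y$.

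Let $\mathbb D$ and $\mathbb F$ be the Chern connection and its curvature. The $y_\nu$ component of $\mathbb D$ is $\partial_{y_\nu}+i\Phi_\nu$, so $\mathbb D\Phi_\nu$ consists of components of $\mathbb F$. By (2.1), the functions $|\mathbb F|^2$, $|\mathbb D\Phi|^2$ and $\mathfrak e$ are comparable.

### c) Subharmonic functions

Define the distance between two Hermitian metrics by $\mathfrak d(H,H')=\sup_{s\ne0}\big|\log(|s|_{H'}/|s|_H)\big|$.

**Lemma 2.2**: *Solutions of (2.2) on a fixed bundle $E$ have these properties.*

- *If $s$ is a holomorphic section of $E$, $E^*$ or $\operatorname{End}E$, then $\log|s|_H$ is subharmonic.*
- *The logarithm of the operator norm of the identity map $(\wedge^kE,H)\to(\wedge^kE,H')$ is subharmonic. So is $\mathfrak d(H,H')$.*
- *Every smooth metric over $\partial B_R$ extends to a solution on $B_R$.*
- *A sequence of solutions whose distance from a fixed metric is locally uniformly bounded has a subsequence that converges in $C^\infty_{loc}$.*

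***Proof of Lemma 2.2***: The first bullet is the standard Bochner inequality. For two Hermitian Yang-Mills metrics, $\log\operatorname{tr}(H^{-1}H')$ is subharmonic [S, Lemma 3.1]. Apply this to $\operatorname{Sym}^m\wedge^kE$, divide by $2m$ and let $m\to\infty$ to get the second bullet.

Donaldson [D2] proved that the Hermitian Yang-Mills Dirichlet problem on a compact Kähler manifold with nonempty boundary has a unique solution. Apply this to $\overline B_R\times(\mathbb R^2/\mathbb Z^2)$. Uniqueness makes the solution independent of $y$, which gives the third bullet. The fourth is the interior estimate of Bando and Siu ([BS, Proposition 1], [JW, Theorem C.1]). □

**Lemma 2.3**: *Let $u\le M$ be subharmonic on $B_R$, with $M\geq 0$. If $u\le0$ outside a set of volume $\theta R^4$, then $u\le c_0\theta^3M$ on $B_{R/2}$.*

***Proof of Lemma 2.3***: Apply the mean value inequality three times on balls of radius $R/6$. □

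### d) The deficit

Suppose that the Higgs field is bounded and has the given vacuum. Let $\ell_k(v)$ be the sum of the $k$ largest of the numbers $\lambda_j\cdot v$. Define

$$
\delta_k(v)=\ell_k(v)-(\text{sum of the }k\text{ largest eigenvalues of }\Phi(v)),\qquad \delta=\sum_j|\lambda_j|^2-|\Phi|^2 .
$$

Each $\delta_k(v)$ is nonnegative and superharmonic, $\delta_N(v)=0$, and $\Delta\delta=-2\alpha^2\mathfrak e$.

Let $v$ be a unit vector. List the numbers $\lambda_j\cdot v$ in decreasing order as $l_k$, and the eigenvalues of $\Phi(v)$ as $l_k'$. Summation by parts gives

$$
\sum_k l_k^2-\sum_k l_k'^2=\sum_{k<N}\delta_k(v)\,(l_k-l_{k+1}+l'_k-l'_{k+1}).
$$

The function $\delta$ is the sum of this expression and the one for the orthogonal unit vector. So $\delta\ge0$, and for a fixed generic $v$,

$$
\delta_k(v)+|l_k-l_k'|\le c_0\delta,\qquad\qquad \delta\le c_0\sum_{k,\nu}\delta_k(\partial_\nu). \tag{2.3}
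$$

The mean of $\delta$ over $\partial B_R$ decreases to zero, and its derivative is a constant multiple of $-R^{-3}\int_{B_R}\mathfrak e$. Finite tension is therefore equivalent to

$$
\operatorname{av}_R\delta\le c_0/R. \tag{2.4}
$$

## 3. The construction of solutions

### a) A patching lemma

The following lemma builds a global solution from local ones. It needs only the distances between the local solutions.

**Lemma 3.1**: *Suppose that a solution $H_n$ on $E$ is given over $B(n,3)$ for each $n\in\mathbb Z^4$. Let $\epsilon_n$ bound $\mathfrak d(H_n,H_m)$ on $B(n,3)\cap B(m,3)$ for all $m$. Suppose that*

$$
V(p)=\sum_n\frac{\epsilon_n}{1+|p-n|^2}
$$

*is finite. Then there is a solution $H$ on $\mathbb R^4$ with $\mathfrak d(H,H_n)\le c_0V$ on each closed ball $\overline B(n,1)$.*

***Proof of Lemma 3.1***: The balls $\overline B(n,1)$ cover $\mathbb R^4$. Let $\chi_n$ be the translates of a cut-off function with values in $[0,1]$, equal to 1 on $B(n,1)$ and supported in $B(n,2)$. Averaging the $H_n$ with a partition of unity gives a metric within $\epsilon_n$ of $H_n$ on $B(n,3)$. Let $H^R$ solve the Dirichlet problem on $B_R$ with this metric as boundary value. Put

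$$
f_n=\mathfrak d(H^R,H_n)-\epsilon_n(1-\chi_n),\qquad f(p)=\max_{|p-n|<3}f_n(p).
$$

At a point where $\chi_n=0$ and $\chi_m=1$, the triangle inequality gives $f_n\le f_m$. So $f$ is locally the maximum of a fixed finite collection of the $f_n$. Each obeys $\Delta f_n\ge-c_0\epsilon_n$.

Let $V'\geq 0$ be the Newtonian potential of a large multiple of $\sum\epsilon_n1_{B(n,3)}$. Then $f-V'$ is subharmonic, and $\epsilon_n\le V'\le c_0V$ on $B(n,3)$. Since $f\le V'$ on $\partial B_R$, the same holds in $B_R$. Let $R\to\infty$ and use the last bullet of Lemma 2.2. □

### b) Lattices and model solutions

A *lattice* is a free $\mathbb C[z]$-submodule $\Lambda\subset\mathbb C(z)^N$ of rank $N$. It defines a holomorphic bundle $E_\Lambda$ over $\mathbb C$, for which any basis of $\Lambda$ is a frame. The standard basis vectors $e_j$ are meromorphic sections. Call a rational function *monic* if it is a quotient of monic polynomials.

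Let $x$ be generic. Consider the elements of $\Lambda$ whose $l$-th coordinate vanishes whenever $\lambda_l\cdot x>\lambda_j\cdot x$. Their $j$-th coordinates form a module with a unique monic generator $q_j^x$. Choosing, for each $j$, one such element with $j$-th coordinate $q_j^x$ gives a basis of $\Lambda$.

Hence $\mathbb R^2$ can be divided into finitely many closed convex sectors $\Sigma$, each equipped with a basis of $\Lambda$ of the form

$$
s_j=q_j\Big(e_j+\sum_{l\ne j}c_{lj}e_l\Big),\qquad c_{lj}=0\ \text{ unless }\lambda_l\cdot x<\lambda_j\cdot x\text{ on the interior of }\Sigma. \tag{3.1}
$$

Here the $c_{lj}$ are rational and $q_j=q_j^x$ for generic $x\in\Sigma$. Fix any such division and let $\Gamma$ be the union of its boundary rays. Let $Z\subset D_\rho$ be a nonempty finite set containing the zeros and poles of all the $q_j$ and the poles of all the $c_{lj}$. Define

$$
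U_j(x,z)=\frac1{2\pi}\sum_{\zeta\in Z}\int_{\mathbb R^2}\operatorname{ord}_\zeta(q_j^y)\left(\frac1{|x-y|^2+|z-\zeta|^2}-\frac1{1+|y|^2}\right)d^2y. \tag{3.2}
$$

This function depends only on $\Lambda$ and is harmonic where $z\notin Z$. Direct estimation gives

$$
|U_j|\le c_0\log r+c_0\log^+\frac1{\operatorname{dist}(z,Z)},\qquad|\nabla U_j|\le\frac{c_0}{\operatorname{dist}(z,Z)}. \tag{3.3}
$$

The expression in large parentheses in (3.2) has integral $-2\pi\log|z-\zeta|$. So, for the $q_j$ belonging to $\Sigma$, the function $U_j+\log|q_j|$ is an integral of the same type over the complement of $\Sigma$. It is harmonic over the interior of $\Sigma$ for all $z$. Its absolute value is at most $c_0\log r$ if $x\in\Sigma$ and $\operatorname{dist}(x,\Gamma)\ge1$.

There are thus three kinds of exact solution on $E_\Lambda$:

- $H^\infty$, defined where $z\notin Z$. The $e_j$ are orthogonal with norms $e^{\lambda_j\cdot x+U_j}$.
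- $H^\Sigma$, defined over the interior of $\Sigma$. The $s_j$ are orthogonal with norms $|q_j|e^{\lambda_j\cdot x+U_j}$.
- $H_0^\Sigma$, defined everywhere. The $s_j$ are orthogonal with norms $e^{\lambda_j\cdot x}$.

**Proposition 3.2**: *There is a unique solution $H_\Lambda$ on $E_\Lambda$ over $\mathbb R^4$ with $\operatorname{av}_R\mathfrak d(H_\Lambda,H^\infty)\to0$. It has bounded Higgs field, vacuum $\{\xi_j\}$ and finite tension.*

***Proof of Proposition 3.2***: The distance between two such solutions is subharmonic with means tending to zero, so it vanishes. The existence proof has three steps.

<u>Step 1</u>: The change of basis between the orthonormal frames of $H^\Sigma$ and $H^\infty$ is, up to phases, unipotent with entries $c_{lj}e^{(\lambda_l-\lambda_j)\cdot x+U_l-U_j}$. So if $x\in\Sigma$ and $\operatorname{dist}(z,Z)\ge1$, then

$$
\mathfrak d(H^\Sigma,H^\infty)\le c_0\log\big(1+r^{c_0}e^{-\operatorname{dist}(x,\Gamma)/c_0}\big). \tag{3.4}
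$$

In the same way, $\mathfrak d(H_0^\Sigma,H^\infty)$ obeys the bound for $|U_j|$ in (3.3) if $x$ is within distance 10 of $\Sigma$. Also, $\mathfrak d(H_0^\Sigma,H^\Sigma)\le c_0\log r$ if $x\in\Sigma$ and $\operatorname{dist}(x,\Gamma)\ge1$.

If $x$ is within distance 10 of both $\Sigma$ and $\Sigma'$, then $\mathfrak d(H_0^\Sigma,H_0^{\Sigma'})\le c_0\log r$. For $|z|\ge\rho+1$ this follows by comparing each with $H^\infty$. For smaller $|z|$ it follows from the maximum principle, since the change of orthonormal frames and its inverse are holomorphic in $z$.

<u>Step 2</u>: Let $n=(x,z)\in\mathbb Z^4$, and pick a sector $\Sigma$ containing $x$. Take $H_n=H^\infty$ if $|z|>\rho+4$. Otherwise take $H_n=H^\Sigma$ if $\operatorname{dist}(x,\Gamma)>4$, and $H_n=H_0^\Sigma$ if not. One can take $\epsilon_n=0$ for $|z|>\rho+10$, and by Step 1,

$$
\epsilon_n\le c_0\min\big(\log r,\ r^{c_0}e^{-\operatorname{dist}(x,\Gamma)/c_0}\big).
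$$

Hence $\sum_{|n|\le R}\epsilon_n\le c_0R\log^2R$. Summing over dyadic shells gives

$$
V\le c_0\log^2r,\qquad\operatorname{av}_RV\le c_0\frac{\log^2R}{R},\qquad V(x,0)\to0, \tag{3.5}
$$

where the last limit is as $x\to\infty$ in any closed cone that meets $\Gamma$ only at the origin.

Let $H_\Lambda$ be the solution from Lemma 3.1. The $H_n$ differ from $H^\infty$ only where $|z|\le\rho+7$. So Step 1 and (3.5) give $\operatorname{av}_R\mathfrak d(H_\Lambda,H^\infty)\to0$.

<u>Step 3</u>: For $v\in\mathbb R^2$, let $g_k(p,v)$ be the logarithm of the norm of the identity map of $\wedge^kE_z$, from $H_\Lambda(p)$ to $H_\Lambda(p+v)$. It is subharmonic in $p$ by Lemma 2.2. Comparison with $H^\infty$ and the gradient bound in (3.3) show that, for $|v|\le R$,

$$
\operatorname{av}_R|g_k(\cdot,v)-\ell_k(v)|\le c_0|v|/R+o(1). \tag{3.6}
$$

Letting $R\to\infty$ gives $g_k\le\ell_k(v)$. Differentiating at $v=0$ shows that the functions $\delta_k(v)$, defined with the given $\lambda_j$, are nonnegative. In particular $\Phi$ is bounded.

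Since $\partial_v\log|s|=\langle\Phi(v)s,s\rangle/|s|^2$ for a fixed $s\in\wedge^kE_z$,

$$
\int_0^1\delta_k(v)(p+tv)\,dt\le\ell_k(v)-g_k(p,v).
$$

Take $v=R\hat v$ with $|\hat v|=1$, and average over $p\in B_R$. The ball $B_R+tv$ contains $B_{R/2}$ for $t\le\frac12$, so (3.6) gives $\operatorname{av}_{R/2}\delta_k(\hat v)\le c_0/R$. This identifies the vacuum, and with (2.3) it gives (2.4). □

### c) When two lattices give the same solution

Let $\mathcal T$ be the group of diagonal matrices whose entries are monic rational functions times constants of modulus one.

**Proposition 3.3**: *The solutions $H_\Lambda$ and $H_{\Lambda'}$ are gauge equivalent if and only if $\Lambda'\in\mathcal T\Lambda$. Sending a matrix to the lattice spanned by its columns identifies $\mathcal R_N/T$ with the set of $\mathcal T$-orbits of lattices.*

***Proof of Proposition 3.3***: Multiplying the $j$-th coordinate by $cf$, with $c$ constant and $f$ monic, replaces $q_j^x$ by $fq_j^x$ and $U_j$ by $U_j-\log|f|$. So elements of $\mathcal T$ intertwine the models $H^\infty$. By uniqueness they intertwine the solutions.

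Conversely, let $g:E_\Lambda\to E_{\Lambda'}$ be a holomorphic isometry. Its entries $g_{jk}$ in the standard basis are meromorphic with finitely many poles. The positive part of

$$
\log|g_{jk}(z)|+(\lambda_j-\lambda_k)\cdot x+U_j'-U_k
$$

has means tending to zero. If $j\ne k$, average over $z\in D_{R/2}$ and over those $x\in D_{R/2}$ with $(\lambda_j-\lambda_k)\cdot x\ge R/c_0$. The mean of $\log|g_{jk}|$ over $D_{R/2}$ is then at most $-R/c_0$ for large $R$, which forces $g_{jk}=0$.

So $g$ is diagonal, and $\log|g_{jj}|+U_j'-U_j$ tends to zero in the mean. The mean of $|\log|g_{jj}||$ over $D_R$ is then $O(\log R)$, so $g_{jj}$ is rational and $\Lambda'=g\Lambda$. By the first paragraph, the leading coefficient of $g_{jj}$ has modulus one.

Each $\mathcal T$-orbit contains a lattice with all $q_j^{(1,0)}=1$, and this lattice is unique up to $T$. It is spanned by the columns of a unipotent upper triangular matrix. Polynomial column operations bring that matrix into $\mathcal R_N$. The result is unique, because a polynomial matrix with limit 1 at infinity equals 1. The remaining action of $T$ is conjugation. □

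## 4. Estimates for a solution of finite tension

Throughout Sections 4–6, $(E,H)$ is any solution with bounded Higgs field, the given vacuum and finite tension.

### a) Curvature bounds

**Lemma 4.1**: *The curvature $\mathbb F$ and all its covariant derivatives are bounded.*

***Proof of Lemma 4.1***: Suppose that $\mathbb F$ is unbounded. The usual point selection gives points $p$ with $M=|\mathbb F(p)|$ arbitrarily large and $|\mathbb F|\le4M$ on $B(p,M^{-1/2})$. Interior estimates for Yang-Mills connections give $|\mathbb D^2\Phi|\le c_0|\mathbb D\mathbb F|\le c_0M^{3/2}$ on the ball of half that radius. Since $\Phi$ is bounded, Taylor's theorem on segments of length $M^{-3/4}$ gives $|\mathbb D\Phi(p)|\le c_0M^{3/4}$. Thus $M\le c_0M^{3/4}$, a contradiction. The same interior estimates now bound the derivatives. □

**Lemma 4.2**: *There is $\kappa>1$ such that the following holds if $L\ge1$ and $\delta(p)\le\kappa^{-1}L^{-4}$. On $B(p,L)$, the eigenvalues of $\Phi_\nu$ differ from the $\lambda_{j\nu}$ by less than a quarter of the least gap between the latter, and each eigenprojection $P$ of $\Phi_\nu$ obeys $|\mathbb DP|+|\mathbb D^2P|\le\kappa e^{-L/\kappa}$.*

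***Proof of Lemma 4.2***: Superharmonicity bounds the integral of $\delta$ over $B(p,8L)$ by $c_0/\kappa$. All derivatives of $\delta$ are bounded, and $|\mathbb F|^2\le c_0|\Delta\delta|$. By interpolation, $\delta$, $\mathbb F$ and $\mathbb D\mathbb F$ are as small as desired on $B(p,4L)$ when $\kappa$ is large. The claim about eigenvalues follows from (2.3).

Write $X^\perp$ for the off-diagonal part of an endomorphism $X$ in an eigenbasis of $\Phi_\nu$. Then $|X^\perp|$ is comparable to $|[\Phi_\nu,X]|$, and

$$
|[X,Y]|\le c_0(|X^\perp||Y|+|X||Y^\perp|).
$$

Put $W=[\Phi_\nu,\mathbb F]$. Differentiating this definition gives $|(\mathbb D\mathbb F)^\perp|\le c_0(|W|+|\mathbb DW|)$. The Yang-Mills equation implies that $\mathbb D^\dagger\mathbb D\Phi_\nu=0$ and that $\mathbb D^\dagger\mathbb D\mathbb F$ is a sum of commutators of components of $\mathbb F$. Therefore

$$
|\mathbb D^\dagger\mathbb DW|\le c_0(|\mathbb F|+|\mathbb D\mathbb F|)(|W|+|\mathbb DW|).
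$$

The $y_\nu$ component of $\mathbb DW$ is $i[\Phi_\nu,W]$, so $|\mathbb DW|\ge|W|/c_0$. It follows that $\Delta|W|^2\ge|W|^2/c_0$ on $B(p,4L)$. The comparison principle gives $|W|\le c_0e^{-L/c_0}$ on $B(p,2L)$.

Finally, $|\mathbb DP|\le c_0|(\mathbb D\Phi_\nu)^\perp|\le c_0|W|$. The bound on $\mathbb D^2P$ follows by interpolation. □

### b) Good planes

Call a quantity *negligible* if it is $O(\exp(-R^{\gamma}))$ as $R\to\infty$, for some fixed $\gamma>0$. Let $P_j$ be the eigenprojections of $\Phi_1$ in increasing order, and put $\mu_j=(\operatorname{tr}P_j\Phi_1,\operatorname{tr}P_j\Phi_2)$. By Lemma 4.2, $\mathbb DP_j$ and $\mathbb D^2P_j$ are negligible within distance $R^{1/50}$ of the set where $\delta\le R^{-1/10}$. On that set, up to negligible errors,

$$
\Phi_\nu=\sum_j\mu_{j\nu}P_j,\qquad|\mu_j-\lambda_j|\le c_0\delta,\qquad|\mathbb F|\le c_0\sum_{k,\nu}|\nabla\delta_k(\partial_\nu)|. \tag{4.1}
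$$

The first statement holds because $i[\Phi_2,P_j]$ is a component of $\mathbb DP_j$. The second follows from (2.3) for $v=(1,0)$ and for one fixed direction so close to $(1,0)$ that the order of the eigenvalues is unchanged. The third comes from differentiating the spectral decompositions of $\Phi_1$ and $\Phi_2$.

A nonnegative superharmonic function $f$ obeys $\int_{B_R}|\nabla f|\le c_0R^{-1}\int_{B_{2R}}f$. So (2.3) and (2.4) give

$$
\int_{B_R}|\nabla\delta_k(\partial_\nu)|\le c_0R^2. \tag{4.2}
$$

Say that $z$ is *good* at scale $R$ if $\delta\le R^{-1/10}$ on $D_{4R}\times\{z\}$. Say that $x$ is good if the same bound holds on $\{x\}\times D_{4R}$.

**Lemma 4.3**: *In either factor, the points of $D_{4R}$ that are not good form a set of area at most $c_0R^{3/2}$.*

***Proof of Lemma 4.3***: The integral of $|\nabla\delta|^2\le c_0\mathfrak e$ over $D_{4R}\times D_{4R}$ is $O(R)$, and that of $\delta$ is $O(R^3)$. Discard a set of slices of area $O(R^{3/2})$, so that on each remaining slice both the mean of $\delta$ and the integral of $|\nabla\delta|^2$ are at most $R^{-1/2}$. Since $\nabla\delta$ is bounded, its $L^{9/4}$ norm on such a slice is $O(R^{-2/9})$. Morrey's inequality bounds the oscillation of $\delta$ there by $c_0R^{1/9}R^{-2/9}$. So the slice is good when $R$ is large. □

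## 5. A meromorphic splitting of $E$

The projections $P_j$ are nearly holomorphic on most of a large ball. This section shows that they are close to meromorphic projections with finitely many poles.

**Proposition 5.1**: *There are meromorphic rank one projections $\pi_1,\dots,\pi_N$ of $E$ and a nonzero polynomial $q$ such that:*

- *$\sum\pi_j=1$, and $\pi_j\pi_k=0$ for $j\ne k$.*
- *Each $q\pi_j$ is holomorphic, and $|q\pi_j|_H\le r^{c_0}$.*
- *For large $R$ there is a set $G_R\subset D_R$ of good points, whose complement in $D_R$ has area $O(R^{3/2})$, such that $|\pi_j-P_j|_H$ is negligible on $D_R\times G_R$.*

***Proof of Proposition 5.1***: Fix $k<N$ and put $P=P_1+\dots+P_k$. Fix $\eta\in(0,\frac18)$ so small that $\lambda_j\cdot v$ increases with $j$ for all $v$ within $4\eta$ of $(1,0)$. The proof has five steps.

<u>Step 1</u>: Choose $x_0\in D_{\eta R}$ so that the points $x_\pm=x_0\pm(R,0)$ are good and

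$$
\int_{\{x_\pm\}\times D_R}|\mathbb F|\le c_0,\qquad\int_{[x_-,x_+]\times D_R}\delta\le c_0R^2. \tag{5.1}
$$

Averaging over $x_0$ shows that this is possible, by Lemma 4.3, (4.1), (4.2) and (2.4).

On $\{x_\pm\}\times D_R$, the function $|\mathbb F|$ has a bounded smooth majorant with bounded integral. Let $\varphi$ be $|z|^2/R^2$ plus a large multiple of the logarithmic potential of this majorant. Then $|\varphi|\le c_0\log R$, and $\operatorname{End}E$ with the weight $e^{-\varphi}$ has curvature at least $R^{-2}/c_0$. Hörmander's estimate ([Hö]; see [De] for bundles) solves $\bar\partial X=\bar\partial P$ on $D_R$ with

$$
\int|X|^2e^{-\varphi}\le c_0R^2\int|\bar\partial P|^2e^{-\varphi}.
$$

Thus $X$ is negligible in $L^2$. By elliptic estimates on unit disks, it is negligible in $C^1$ on $D_{R-1}$.

Let $P^\pm(z)$ be the spectral projection of the holomorphic endomorphism $P-X$ for its eigenvalues near 1. It is holomorphic, and $P^\pm-P(x_\pm,\cdot)$ is negligible in $C^1$ for the metric $H(x_\pm,\cdot)$.

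<u>Step 2</u>: Let $z$ be good. Fix $s\in\operatorname{im}P^+(z)$, and move from $x_+$ along a segment to $x_-$ or to a point of $D_{\eta R}$. If $v$ is the direction of motion, then $\nabla_vs=\Phi(v)s$. By (4.1), the ratio $\varrho=|(1-P)s|/|Ps|$ obeys

$$
\varrho'\le-\varrho/c_0+(\text{negligible})(1+\varrho)^2 .
$$

It is negligible at the start, so it stays negligible. Thus $\operatorname{im}P^+(z)$ is negligibly far from $\operatorname{im}P(x,z)$ along the segment. The same argument, starting at $x_-$, shows that $\ker P^-(z)$ is negligibly far from $\ker P(x,z)$ for $x\in D_{\eta R}$.

Let $\Pi^R(z)$ be the projection onto $\operatorname{im}P^+(z)$ along $\ker P^-(z)$. It is meromorphic, and

$$
|\Pi^R-P|_H\ \text{ is negligible if }x\in D_{\eta R}\text{ and }z\in D_{R/2}\text{ is good}. \tag{5.2}
$$

<u>Step 3</u>: This step bounds the number of poles of $\Pi^R$. They lie among the zeros of

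$$
\sigma=\det\big(P^-:\operatorname{im}P^+\to\operatorname{im}P^-\big).
$$

Give the source the metric $H(x_+,\cdot)$ and the target the metric $H(x_-,\cdot)$. Then $\sigma$ is a holomorphic section of a Hermitian line bundle. The two subbundles have negligible second fundamental forms. So, by (5.1), the curvature of this line bundle is bounded both pointwise and in $L^1(D_{R/2})$.

Put $f=\log|\sigma|+2R\sum_{j\le k}\lambda_{j1}$. Integrating $\delta_k(-\partial_1)\ge0$ along $[x_-,x_+]$ gives $f\le1$ for all $z$. If $z$ is good, Step 2 and (4.1) give the rate of change of the volume element of $\operatorname{im}P^+(z)$ along this segment, and hence

$$
f(z)\ge-1-c_0\int_{[x_-,x_+]\times\{z\}}\delta. \tag{5.3}
$$

On $D_{R/2}$, write $f=\phi+\log|t|$, where $\phi$ is the Dirichlet Green's potential of the curvature and $t$ is a holomorphic function. Then $|\phi|\le c_0\log R$, and the mean of $|\phi|$ is at most $c_0$. The mean value inequality gives $|t|\le c_0$ on $D_{R/3}$. By (5.1) and (5.3), there is a point of $D_{R/100}$ where $|t|\ge1/c_0$. Jensen's formula now bounds the number of zeros of $t$ in $D_{R/4}$ by a constant *independent of $R$*.

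Let $q_R$ be the monic polynomial with these zeros. The function $R^{\deg q_R}t/q_R$ is bounded by $c_0$ on $D_{R/3}$, has no zeros in $D_{R/4}$, and has modulus at least $1/c_0$ at the point just found. Harnack's inequality gives $|q_R/t|\le R^{c_0}$ on $D_{R/8}$.

For fixed $z$, the metrics $H(x,z)$ with $|x|\le2R$ are within distance $c_0R$ of each other. Apply Cramer's rule to $\Pi^R=(P^-|_{\operatorname{im}P^+})^{-1}P^-$. It shows that $q_R\Pi^R$ is holomorphic, with norm at most $e^{c_0R}$, on $B_{\eta R}$.

<u>Step 4</u>: The logarithms of $|q_R\Pi^R|$ and $|q_Rq_{2R}(\Pi^R-\Pi^{2R})|$ are subharmonic and at most $c_0R$ on $B_{\eta R}$. Outside a set of volume $O(R^{-1/2})R^4$, they are at most $c_0\log R$ and $-R^{\gamma}$ respectively, by (5.2) and Lemma 4.3. Here $\gamma\in(0,1)$ is fixed. Subtract these bounds and apply Lemma 2.3 with $M=c_0R$ and $\theta=c_0R^{-1/2}$. It follows that on all of $B_{\eta R/2}$,

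$$
|q_R\Pi^R|\le R^{c_0},\qquad|q_Rq_{2R}(\Pi^R-\Pi^{2R})|\ \text{ is negligible}. \tag{5.4}
$$

<u>Step 5</u>: The passage to the limit follows an idea of Gonchar [Go] from rational approximation. Let $R$ run over large powers of 2. Let $\mathcal N$ be the union of the disks of radius $1/R$ about the zeros of $q_R$. If the first $R$ is large, the radii sum to less than $\frac1{10}$. So about any center, every interval of radii of length 1 contains the radius of a circle that misses $\mathcal N$.

Off $\mathcal N$ one has $|q_R|\ge R^{-c_0}$. By (5.4), $\Pi^R$ converges there to a projection $\Pi_k$ of rank $k$. On the part of $B_{\eta R/2}$ where $z\notin\mathcal N$, the difference $\Pi_k-\Pi^R$ is negligible and $|\Pi_k|\le R^{c_0}$.

Rescale each $q_R$ to have a unit vector of coefficients. A subsequence converges to a polynomial $q\ne0$. Along it, $q_R\Pi^R$ converges uniformly on arbitrarily large circles that miss $\mathcal N$, and hence inside them. So $q\Pi_k$ extends holomorphically to $\mathbb C$.

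The bound $|q\Pi_k|\le r^{c_0}$ holds where $z\notin\mathcal N$. Lemma 4.1 gives $\Delta_z\log|q\Pi_k|\ge-c_0$ for each fixed $x$. The maximum principle on disks of radius at most 1 whose boundaries miss $\mathcal N$ extends the bound to all $z$. Also, (5.2) at a dyadic scale comparable to $R/\eta$ shows that $\Pi_k-P$ is negligible on a set $D_R\times G_R$ of the required kind.

Do this for every $k$, and take a common $q$ and $G_R$. The section $q^2(\Pi_k\Pi_l-\Pi_{\min(k,l)})$ is holomorphic, grows polynomially, and is negligible on most of $B_R$. The means of the logarithm of its norm tend to $-\infty$, so it vanishes. Set $\pi_j=\Pi_j-\Pi_{j-1}$, with $\Pi_0=0$ and $\Pi_N=1$. □

## 6. Proof of Theorem 1.1

By Propositions 3.2 and 3.3, it remains to show that $H=H_\Lambda$ for some lattice $\Lambda$. The argument has four parts.

*Part 1*: This part finds the lattice. The image of $\pi_j$ extends across the poles to a line subbundle of $E$. Choose a nowhere zero holomorphic section $e_j$ of it, and write $\pi_j=e_j\otimes f_j$. Then $qf_j$ is a holomorphic section of $E^*$.

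The functions $u=\log|e_j|_H$ and $\log|qf_j|_H$ are subharmonic, and their sum is at most $c_0\log r$. By Jensen's formula in $\mathbb R^4$, the measure $\mathfrak m=\Delta u$ obeys $\mathfrak m(B_R)\le c_0R^2\log R$. Hence

$$
u(p)=h(p)-\frac1{4\pi^2}\int\Big(\frac1{|p-p'|^2}-\frac1{1+|p'|^2}\Big)\,d\mathfrak m(p'),
$$

where $h$ is harmonic on $\mathbb R^4$ and $\operatorname{av}_R|u-h|\le c_0\log^2R$.

The derivative $\partial_\nu u=\langle\Phi_\nu e_j,e_j\rangle/|e_j|^2$ is bounded. It equals $\lambda_{j\nu}+o(1)$ on $D_R\times G_R$, by (4.1) and Proposition 5.1. Average $\partial_\nu h$ against a radial bump function of width $R$ about any point, and let $R\to\infty$. This gives $\partial_\nu h=\lambda_{j\nu}$. So $h=\lambda_j\cdot x+\operatorname{Re}g(z)$ with $g$ entire. Replace $e_j$ by $e^{-g}e_j$. Since $1\le|e_j||f_j|\le r^{c_0}/|q|$, one now has

$$
\operatorname{av}_R\big|\log|e_j|-\lambda_j\cdot x\big|+\operatorname{av}_R\big|\log|f_j|+\lambda_j\cdot x\big|\le c_0\log^2R. \tag{6.1}
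$$

Let $\Lambda$ consist of the rational vectors $(\varphi_j)$ for which $\sum\varphi_je_j$ is a holomorphic section of $E$. It lies between $\mathbb C[z]^N$ and $q^{-1}\mathbb C[z]^N$, and it is cut out by conditions on finitely many Laurent coefficients. So it is a lattice, and $E_\Lambda=E$.

Put $H'=H_\Lambda$, and mark the objects belonging to $H'$ with primes. By (6.1) and (3.3), both $H$ and $H'$ have mean distance $O(\log^2R)$ from the metric in which the $e_j$ are orthogonal with norms $e^{\lambda_j\cdot x}$. Subharmonicity gives

$$
\mathfrak d(H,H')\le c_0\log^2r. \tag{6.2}
$$

*Part 2*: Let $\Omega$ be the part of $B_R$ where $\delta+\delta'<R^{-1/10}$. By (2.4), its complement in $B_R$ has relative volume $O(R^{-9/10})$.

Let $I:(E,H)\to(E,H')$ be the identity map. It is holomorphic. By (6.2) and Lemma 4.1, the norms of $I$, $I^{-1}$ and $\mathbb DI$ on $B_{2R}$ are at most $\exp(c_0\log^2R)$. A negligible quantity remains negligible when multiplied by such a factor.

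Within distance $R^{1/50}$ of $\Omega$, up to a negligible error,

$$
\nabla_1(P_k'IP_j)=(\mu'_{k1}-\mu_{j1})P_k'IP_j .
$$

If $j\ne k$, the coefficient has a fixed sign and is bounded away from zero. Integrate over a segment of length $R^{1/50}$ in the direction of growth. The bound on $I$ at the far end shows that $P_k'IP_j$ is negligible on $\Omega$. So there $I=\sum S_j$ up to a negligible error, where $S_j=P_j'IP_j$, and $\big|\log|S_j|\big|\le M$ with $M=c_0\log^2R$.

The map $S_j$ is a nowhere zero section of the line bundle $\operatorname{Hom}(\operatorname{im}P_j,\operatorname{im}P_j')$. Give this bundle the projected connection, write the covariant derivative of $S_j$ as $\vartheta S_j$, and let $\psi$ be the $(0,1)$ part of $\vartheta$. The $(1,1)$ part of the curvature $d\vartheta$ is

$$
\bar\partial\partial\log|S_j|^2+\partial\psi-\bar\partial\bar\psi .
$$

Its contraction with the Kähler form is negligible, because $H$ and $H'$ are Hermitian Yang-Mills and $\mathbb DP_j$, $\mathbb DP_j'$ are negligible. Since $I$ is holomorphic, $\psi$ and its first derivatives are negligible too. Therefore $\Delta\log|S_j|$ is negligible on $\Omega$.

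*Part 3*: Let $\chi$ be a continuous function of $\delta+\delta'$ with values in $[0,1]$, equal to 1 below $\frac12R^{-1/10}$ and to 0 above $R^{-1/10}$. Let $h_R$ be the harmonic function on $B_R$ with boundary values $\chi\log|S_j|$. Then $|h_R|\le M$, and on $\partial\Omega$,

$$
\big|\log|S_j|-h_R\big|\le2MR^{1/10}(\delta+\delta').
$$

The right side is superharmonic. So the inequality holds throughout $\Omega$, up to a negligible error.

Put $w_j=\log(|e_j|_{H'}/|e_j|_H)$. By Proposition 5.1, $w_j-\log|S_j|$ is negligible on the part of $\Omega$ where $z\in G_R$. On the rest of $B_R$, use (6.2). With (2.4), this gives

$$
\operatorname{av}_R|w_j-h_R|\le c_0MR^{-1/2}\le c_0R^{-1/3}.
$$

Hence $|h_R-h_{2R}|\le c_0R^{-1/3}$ on $B_{R/2}$. Along powers of 2, the $h_R$ converge to an entire harmonic function of growth $O(\log^2r)$. This limit is a constant $c_j$, and $\operatorname{av}_R|w_j-c_j|\to0$.

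*Part 4*: Replace $e_j$ by $e^{c_j}e_j$. This multiplies $\Lambda$ by a constant diagonal matrix and does not change the $U_j$. Now

$$
\operatorname{av}_R\big|\log|e_j|_H-\lambda_j\cdot x-U_j\big|\to0. \tag{6.3}
$$

The distance from $H$ to its diagonal part in the basis $e_j$ is negligible on $D_R\times G_R$. Everywhere, it is at most $c_0+\max_j\log|\pi_j|$. By Proposition 5.1 its means tend to zero. With (6.3), this gives $\operatorname{av}_R\mathfrak d(H,H^\infty)\to0$ for the new lattice. The uniqueness in Proposition 3.2 says that $H=H_\Lambda$. □

## 7. Webs and junctions: Proofs of Theorems 1.2, 1.3 and 1.4

### a) The polygon

***Proof of Theorem 1.2***: Use the sections $e_j$ and the lattice from Part 4 of Section 6. Put $d_j(x)=\deg q_j^x$. The polygon will be

$$
Q=\text{convex hull of }\Big\{\sum_jd_j(x)\,\xi_j\ :\ x\text{ generic}\Big\},
$$

oriented counterclockwise. Changing the lattice by $\mathcal T$ translates $Q$.

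Match the eigenvalues of $\Phi_\nu$ with the $\lambda_{j\nu}$ in order of size, and write them as $\lambda_{j\nu}+m_{j\nu}$. Each $m_{j\nu}$ is a difference of two of the $\delta_k(\partial_\nu)$, with $\delta_0=0$. The functions $R\,\delta_k(\partial_\nu)(Rp)$ are nonnegative, superharmonic and bounded in $L^1_{loc}$. So the family $R\,m_{j\nu}(Rp)$ is precompact in $L^1_{loc}$.

After subtracting constants, $U_j(Rp)$ converges in $L^1_{loc}$ to a function $\hat U_j$. This is given by (3.2) with $Z=\{0\}$ and with $d_j(y)$ in place of the order. It obeys $\Delta\hat U_j=-2\pi d_j(x)[z=0]$, where $[z=0]$ is area measure on $\mathbb R^2\times\{0\}$.

On $D_R\times G_R$, the function $m_{j\nu}$ differs negligibly from $\partial_\nu(\log|e_j|-\lambda_j\cdot x)$. The indicator function of $G_R$ does not depend on $x$, and after rescaling it tends to 1 in measure. So (6.3) identifies the limit: $R\,m_{j\nu}(Rp)\to\partial_\nu\hat U_j$.

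Now $\delta=-\sum(2\lambda_{j\nu}m_{j\nu}+m_{j\nu}^2)$. The quadratic terms vanish in the rescaled limit, because $m_{j\nu}(Rp)$ is bounded and tends to zero in measure. Since $\mathfrak e=-\Delta\delta/(2\alpha^2)$,

$$
R^3\mathfrak e(Rp)\ \longrightarrow\ -\frac{2\pi}{\alpha^2}\operatorname{div}\Big(\sum_jd_j(x)\lambda_j\Big)\,[z=0]. \tag{7.1}
$$

The piecewise linear function $h(x)=-\sum d_j(x)\lambda_j\cdot x$ is continuous. Indeed, fix $x_*$ and a number $t$, and let $J=\{j:\lambda_j\cdot x_*\le t\}$. For generic $x$ near $x_*$, the product $\prod_{j\in J}q_j^x$ is the monic determinant of $\Lambda\cap\operatorname{span}\{e_j:j\in J\}$, which is independent of $x$. So the sum of the $d_j$ over each set of indices tied at $x_*$ does not jump.

By (7.1), $\Delta h\ge0$. So $h$ is convex, and it is the support function of the convex hull of the points $-\sum d_j(x)\lambda_j$. The Laplacian of a polygon's support function is the sum, over edges, of the edge length times length measure on the outer normal ray. This polygon is $\alpha Q$ turned counterclockwise by a right angle, so its outer normals point along the edge vectors of $Q$. This proves the theorem. □

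### b) Higgs fields that do not commute

**Proposition 7.1**: *Suppose that $N\ge3$ and that no three of the $\lambda_j$ are collinear. Let $Y\subset\mathbb C^N$ be a 2-dimensional subspace on which any two coordinate functions are independent. Let $\Lambda=\{s\in\mathbb C[z]^N:s(0)\in Y\}$. Then $[\Phi_1,\Phi_2]$ is not identically zero for $H_\Lambda$.*

***Proof of Proposition 7.1***: The proof has three steps.

<u>Step 1</u>: Let $\Sigma_{jk}$ be the set of $x$ for which $\lambda_j\cdot x$ and $\lambda_k\cdot x$ are the two largest of the numbers $\lambda_l\cdot x$. Use those $\Sigma_{jk}$ with nonempty interior as the sectors in Section 3b. For the basis (3.1), take $s_j,s_k\in Y$ dual to the $j$-th and $k$-th coordinates, and $s_l=ze_l$ for the other indices.

The rotations of the $z$ plane preserve $\Lambda$, $H^\infty$ and (2.2). By uniqueness they preserve $H_\Lambda$. They act on the fiber $\Lambda/z\Lambda$ with weight 0 on $Y$ and weight 1 on a complement. These two subspaces are therefore orthogonal for every $H_\Lambda(x,0)$. So $\Phi_\nu(x,0)$ preserves $Y$, and it acts there as $\frac12H_Y^{-1}\partial_\nu H_Y$, where $H_Y(x)$ is the restricted metric.

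The Hermitian metrics on $Y$ modulo scale form hyperbolic 3-space. Thus $H_Y$ defines a smooth map $\Psi:\mathbb R^2\to\mathbb H^3$. Commuting traceless Hermitian $2\times2$ matrices are proportional. So if $[\Phi_1,\Phi_2]=0$, then $d\Psi$ has rank at most 1 everywhere.

<u>Step 2</u>: The points at infinity of $\mathbb H^3$ are the lines in $Y$. Let $\omega_j$ be the line on which the $j$-th coordinate vanishes. These points are distinct. Let $\gamma_{jk}$ be the geodesic from $\omega_j$ to $\omega_k$. It consists of the metrics that make $s_j$ and $s_k$ orthogonal.

For $\Sigma=\Sigma_{jk}$, the local solutions $H^\Sigma$ and $H_0^\Sigma$ therefore restrict to points of $\gamma_{jk}$, with $\log(|s_j|/|s_k|)=(\lambda_j-\lambda_k)\cdot x+O(\log r)$. By Lemma 3.1, $\Psi(x)$ is within $c_0V(x,0)$ of such a point. Two consequences follow from (3.5) as $x\to\infty$.

- In a closed cone of directions where $\lambda_j\cdot x$ is strictly the largest, $\Psi(x)\to\omega_j$.
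- Near a ray where $\lambda_j\cdot x$ and $\lambda_k\cdot x$ tie for largest, the distance from $\Psi(x)$ to $\gamma_{jk}$ tends to zero. (Such a ray lies in the interior of $\Sigma_{jk}$, because no three $\lambda_l$ are collinear.)

Let $\mathcal C$ be the ideal polygon that joins the $\omega_j$ in the order in which the $\lambda_j$ occur as vertices of their convex hull. Work in the closed ball $\overline{\mathbb H}{}^3$. For any neighborhood of $\mathcal C$ and all large $R$, the loop $\Psi(\partial D_R)$ lies in that neighborhood and is homotopic there to $\mathcal C$.

<u>Step 3</u>: The polygon $\mathcal C$ has at least three vertices, so its sides are distinct geodesics. Choose a short arc that lies on only one side. Map $\mathcal C$ to the unit circle by wrapping this arc once around it and collapsing the rest to a point. Extend to $\overline{\mathbb H}{}^3$, and approximate the extension by a smooth map $\Theta$ to $\mathbb R^2$.

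For large $R$, the loop $\Theta\circ\Psi(\partial D_R)$ winds once around all points near the origin. So the image of $\Theta\circ\Psi$ contains an open set. By Sard's theorem, $d\Psi$ has rank 2 somewhere. □

***Proof of Theorem 1.3***: In Proposition 7.1, take $Y$ to be the subspace of $\mathbb C^3$ where the coordinates sum to zero. The lattice has basis $ze_1$, $e_2-e_1$, $e_3-e_1$. The element $\operatorname{diag}(-1/z,1,1)$ of $\mathcal T$ carries it to the lattice of the matrix in the theorem. Since $[\Phi_1,\Phi_2]=-\alpha^2[a_1,a_2]$, the form $a\wedge a$ is not identically zero.

For the first of these lattices, $d_j(x)=1$ when $\lambda_j\cdot x$ is the smallest of the three numbers, and $d_j(x)=0$ otherwise. So $Q$ is the triangle $\xi_1\xi_2\xi_3$. □

***Proof of Theorem 1.4***: The equations decouple over the center and the simple factors of $\mathfrak g$. If all simple factors are $\mathfrak{su}(2)$, apply Taubes' theorem to each.

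Any other compact simple Lie algebra contains $\mathfrak{su}(3)$ or $\mathfrak{sp}(2)$. Indeed, two adjacent simple roots generate a subalgebra of type $A_2$, $B_2$ or $G_2$, and the last contains $\mathfrak{su}(3)$. An inclusion of Lie algebras carries solutions on $\mathbb R^4$ to solutions. By Theorem 1.3, it remains to treat $\mathfrak{sp}(2)$.

Take $N=4$, with $\lambda_1,\lambda_2$ independent, $\lambda_3=-\lambda_1$ and $\lambda_4=-\lambda_2$. (The ordering of the labels plays no role here.) Give $\mathbb C^4$ the symplectic form $\omega=e^1\wedge e^3+e^2\wedge e^4$. Let $Y$ be the graph of a symmetric $2\times2$ matrix whose entries and determinant are nonzero. It is Lagrangian, and Proposition 7.1 applies to it.

The form $\omega/z$ is a perfect pairing on $\Lambda$, so it identifies $E_\Lambda$ with its dual. Passing to the dual metric is then an operation that preserves $\mathfrak d$ and sends solutions to solutions. For generic $x$, one has $q_1^xq_3^x=q_2^xq_4^x=z$. Hence

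$$
U_1+U_3=U_2+U_4=-\log|z|,
$$

which says that this operation fixes $H^\infty$. By uniqueness it fixes $H_\Lambda$.

In a symplectic basis of $\Lambda$, the matrix $H_\Lambda$ and its positive square root therefore lie in $Sp(4,\mathbb C)$. In the unitary frame $H_\Lambda^{-1/2}$, both $A$ and $a$ take values in $\mathfrak{sp}(4,\mathbb C)\cap\mathfrak u(4)=\mathfrak{sp}(2)$. The Higgs field is bounded by Proposition 3.2, and $a\wedge a$ is not identically zero by Proposition 7.1. □

## References

[B] M. Bleher, *Growth of the Higgs field for Kapustin-Witten solutions on ALE and ALF gravitational instantons*, arXiv:2306.17017.

[BS] S. Bando and Y.-T. Siu, *Stable sheaves and Einstein-Hermitian metrics*, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994, 39–50.

[De] J.-P. Demailly, *Estimations $L^2$ pour l'opérateur $\bar\partial$ d'un fibré vectoriel holomorphe semi-positif au-dessus d'une variété kählérienne complète*, Ann. Sci. École Norm. Sup. 15 (1982), 457–511.

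[D1] S. K. Donaldson, *Nahm's equations and the classification of monopoles*, Comm. Math. Phys. 96 (1984), 387–407.

[D2] S. K. Donaldson, *Boundary value problems for Yang-Mills fields*, J. Geom. Phys. 8 (1992), 89–122.

[GW] D. Gaiotto and E. Witten, *Knot invariants from four-dimensional gauge theory*, Adv. Theor. Math. Phys. 16 (2012), 935–1086.

[Go] A. A. Gonchar, *On the convergence of generalized Padé approximants of meromorphic functions*, Mat. Sb. 98 (1975), 564–577.

[HM] S. He and R. Mazzeo, *The extended Bogomolny equations with generalized Nahm pole boundary conditions, II*, arXiv:1806.06314.

[Hö] L. Hörmander, *$L^2$ estimates and existence theorems for the $\bar\partial$ operator*, Acta Math. 113 (1965), 89–152.

[Hu] J. Hurtubise, *The classification of monopoles for the classical groups*, Comm. Math. Phys. 120 (1989), 613–641.

[J] S. Jarvis, *Euclidean monopoles and rational maps*, and *Construction of Euclidean monopoles*, Proc. London Math. Soc. 77 (1998), 170–192 and 193–214.

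[JW] A. Jacob and T. Walpuski, *Hermitian Yang-Mills metrics on reflexive sheaves over asymptotically cylindrical Kähler manifolds*, arXiv:1603.07702.

[KW] A. Kapustin and E. Witten, *Electric-magnetic duality and the geometric Langlands program*, arXiv:hep-th/0604151.

[LY] K.-M. Lee and H.-U. Yee, *BPS string webs in the 6-dim (2,0) theories*, arXiv:hep-th/0606150.

[Li] Y. Li, *A note on singular Hermitian Yang-Mills connections*, arXiv:1906.10565.

[NO] Á. Nagy and G. Oliveira, *The Kapustin-Witten equations on ALE and ALF gravitational instantons*, arXiv:1906.05435.

[S] C. T. Simpson, *Constructing variations of Hodge structure using Yang-Mills theory and applications to uniformization*, J. Amer. Math. Soc. 1 (1988), 867–918.

[T] C. H. Taubes, *Growth of the Higgs field for solutions to the Kapustin-Witten equations on $\mathbb R^4$*, arXiv:1701.03072.
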